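# Quadric motives over arbitrary number fields and scissors congruence of algebraic polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown proved that for a totally real field $k$ the groups $\mathrm{Ext}^1_{\mathrm{MT}(k)}(\mathbb Q(0),\mathbb Q(n))$ are generated by motives of simplices relative to a quadric. We prove that over every number field these motives span the whole Hopf algebra of framed mixed Tate motives. Over $\overline{\mathbb Q}$, the only relations among them are the scissors congruence relations. We express $\zeta_k^*(1-n)$ as a determinant of hyperbolic volumes for all $k$ and all $n\ge2$. We also prove Goncharov's conjectures on the hyperbolic and spherical Dehn complexes for polytopes with algebraic vertices.

## 1. Introduction

Throughout, $\overline{\mathbb Q}\subset\mathbb C$, $F$ is any subfield of $\overline{\mathbb Q}$, $k$ is a number field, and $c$ is complex conjugation. Quadratic spaces are nondegenerate. Let $\mathrm{MT}(F)$ be the category of mixed Tate motives over $F$, and $\mathcal A(F)$ its graded Hopf algebra of framed objects. Put
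$$E_n(F)=\mathrm{Ext}^1_{\mathrm{MT}(F)}(\mathbb Q(0),\mathbb Q(n))=K_{2n-1}(F)\otimes\mathbb Q .$$

### 1.1. Definitions

Let $(V,q)$ be a quadratic space of dimension $d$ over $F$. A finite set of $F$-points of $\mathbb P(V)$ is *admissible* if each of its subsets spans a nondegenerate subspace. A *simplex* is an ordered admissible set $x=(x_1,\dots,x_d)$ spanning $V$.

Suppose $d=2n>0$. An *orientation* is one of the two elements $o\in\Lambda^{2n}V_{\overline{\mathbb Q}}$ with Gram determinant $(-1)^n$. On the line $\mathrm{or}(V)=\mathbb Qo$, the group $O(V)$ acts by the determinant. The group $\mathrm{Gal}(\overline{\mathbb Q}/F)$ acts on it by the character $\chi_V$ of $F(\sqrt{(-1)^n\det V})$. Put
$$E(V)=\{\xi\in E_n(\overline{\mathbb Q}):\ \sigma\xi=\chi_V(\sigma)\xi\ \text{ for all }\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/F)\}.$$

The *scissors congruence group* $S(V)$ is the $\mathbb Q$-vector space generated by oriented simplices $[x;o]$, with the following relations.

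1. $[x;o]$ is alternating in the $x_i$ and odd in $o$.
2. $[gx;go]=[x;o]$ for $g\in O(V)$.
3. $\sum_i(-1)^i[x_0,\dots,\widehat{x_i},\dots,x_{2n};o]=0$ for admissible $\{x_0,\dots,x_{2n}\}$. Terms that do not span $V$ are omitted.

Let $S(F)=\mathbb Q\oplus\bigoplus_V S(V)$, summed over isometry classes, with $S(V)$ in degree $n$. This is a Hopf algebra (§4). The product is the join of simplices in an orthogonal sum. The reduced coproduct is the *Dehn invariant*
$$\bar\Delta[x;o]=\sum_I\mathrm{sgn}(I)\,[x_I;o_I]\otimes[x^I;o^I].$$
Here $I$ runs over the nonempty proper subsets of even size, and $\mathrm{sgn}(I)$ is the sign of the shuffle $(I,I^c)$. The face $x_I$ is a simplex in its span $\langle x_I\rangle$. The simplex $x^I$ is the projection of the other vertices to $\langle x_I\rangle^\perp$, and $o=o_I\wedge o^I$.

If $F\subset\mathbb R$ and $V_{\mathbb R}$ has signature $(d-1,1)$, call $V$ *Lorentzian*. Allowing only points with $q<0$ gives a group $S^h(V)$. It is the rational scissors congruence group of compact hyperbolic polytopes of dimension $2n-1$ with $F$-rational vertices. It has a volume map to $\mathbb R$ and a natural map to $S(V)$. Its Dehn invariant takes values in $\bigoplus S^h(U)\otimes S(U^\perp)$.

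The *quadric motive* of a simplex is
$$h(x)=H^{2n-1}\big(\mathbb P(V)\smallsetminus\{q=0\},\ \text{the faces of }x\big)\in\mathrm{MT}(\overline{\mathbb Q}).$$
With its natural framing it defines a map $\mathrm{mot}:S(F)\to\mathcal A(\overline{\mathbb Q})$ (§5). Over algebraically closed fields, these constructions are due to Goncharov [Go].

### 1.2. Previous results

* **Goncharov [Go]** attached a class in $K_{2n-1}(\overline{\mathbb Q})\otimes\mathbb Q$ to each algebraic hyperbolic or spherical polytope with zero Dehn invariant. He conjectured that this map is injective and that the Dehn complexes map to $K$-theory (Conjectures 1.7 and 1.8), and he asked whether these maps are isomorphisms. He also predicted that his scissors congruence Hopf algebra describes mixed Tate motives. In dimension three ($n=2$), the isomorphisms with $K$-theory follow from work of Dupont, Parry and Sah; see [Du].
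* **Brown [Br]** asked whether quadric motives generate the groups $E_n(k)$ ("generation"), and whether the category $C^q(k)$ that they span is all of $\mathrm{MT}(k)$ ("freeness"). He proved generation, and a formula for $\zeta_k^*(1-n)$ as a determinant of hyperbolic volumes, for totally real $k$ and odd $n\geq 3$. He also treated certain quadratic extensions of such fields, and all number fields when $n=2$.
* **Campbell and Zakharevich [CZ]**, following Cathelineau [Ca], related the Dehn complexes to the homology of orthogonal groups. They reduced the generalized Hilbert third problem to a surjectivity statement and an injectivity statement, which they left open.
* **Kupers, Rudenko and Sierra [KRS]** recently identified the motivic Lie coalgebra of any number field with one built from the homology of general linear groups. Hence multiple polylogarithms span $\mathcal A(k)$ and express $\zeta_k(n)$. Rudenko [Ru] had expressed volumes of orthoschemes by multiple polylogarithms. These results do not compute the scissors congruence groups or their Dehn kernels.

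### 1.3. New results

Let $\Sigma_n$ be the split space, with form $s_1t_1+\dots+s_nt_n$. Let $\mathcal Q_n(F)\subset S(\Sigma_n)$ consist of the elements whose Dehn invariant has no component in $S(U)\otimes S(U^\perp)$ with $U$ nonsplit. Put $\mathcal Q_0(F)=\mathbb Q$.

**Theorem A.** *For every $F\subset\overline{\mathbb Q}$, the map $\mathrm{mot}$ induces an isomorphism of graded Hopf algebras $\mathcal Q(F)\cong\mathcal A(F)$. In particular,*
$$S(\overline{\mathbb Q})\cong\mathcal A(\overline{\mathbb Q}).$$
*Every object of $\mathrm{MT}(k)$ becomes, over $\overline{\mathbb Q}$, a subquotient of a direct sum of Tate twists of motives of $k$-rational simplices in split spaces. Thus $C^q(k)=\mathrm{MT}(k)$ for every number field $k$.*

**Theorem B.** *For every even-dimensional $V\neq0$ over $F$, the map $\mathrm{mot}$ sends the kernel of the Dehn invariant on $S(V)$ isomorphically onto $E(V)$. There is a noncanonical isomorphism*
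$$S(V)\cong\bigoplus_{V_1\perp\dots\perp V_r\cong V}E(V_1)\otimes\dots\otimes E(V_r),$$
*summed over sequences of isometry classes of nonzero even-dimensional spaces. For Lorentzian $V$, both statements hold for $S^h(V)$, with the sum restricted to Lorentzian $V_1$.*

**Theorem C.** *Let $k$ be any number field and $n\ge2$. Let $\sigma_1,\dots,\sigma_\ell:k\to\mathbb C$ represent the infinite places if $n$ is odd, and the complex places if $n$ is even. Then*
$$\zeta_k^*(1-n)\in\mathbb Q^\times\cdot\pi^{-(n-1)\ell}\det\big(\mathrm{vol}(z_{ij})\big)_{1\le i,j\le\ell},$$
*where each $z_{ij}$ is a rational combination of compact hyperbolic $(2n-1)$-simplices and has zero Dehn invariant. The simplices in $z_{ij}$ are defined over the field $(\sigma_i(k)\cdot c\sigma_i(k))\cap\mathbb R$.*

(The normalizing power is printed as $\pi^{-n}$ per entry in the arXiv version of [Br]. The power above agrees with Humbert's formula for $n=2$.)

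Now take $F=\overline{\mathbb Q}\cap\mathbb R$ and $\dim V=2n$. Write $\mathcal H_n=S^h(V)$ for Lorentzian $V$, and $\mathcal S_n=S(V)$ for positive definite $V$. These are Goncharov's hyperbolic and reduced spherical scissors congruence groups of algebraic polytopes, tensored with $\mathbb Q$. They embed in the corresponding groups over $\mathbb R$: by the Tarski–Seidenberg theorem, the finitely many points and isometries occurring in a relation can be taken algebraic.

**Theorem D.** *For $\mathcal X=\mathcal H$ or $\mathcal S$ and every $n\geq1$, the Dehn (cobar) complex*
$$\mathcal X_n\to\bigoplus_{a+b=n}\mathcal X_a\otimes\mathcal S_b\to\bigoplus_{a+b+e=n}\mathcal X_a\otimes\mathcal S_b\otimes\mathcal S_e\to\cdots\qquad(a,b,e,\ldots\ge1)$$
*is exact except at its first term. The map $\mathrm{mot}$ identifies the kernel there with an eigenspace of $c$ on $K_{2n-1}(\overline{\mathbb Q})\otimes\mathbb Q$. The eigenvalue is $(-1)^{n-1}$ for $\mathcal H$ and $(-1)^n$ for $\mathcal S$.*

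So the Dehn invariant and Goncharov's $K$-theory class are complete invariants in $\mathcal H_n$ and $\mathcal S_n$, and every class of the correct parity occurs.

**Method and scope.** The strategy is the one used in [KRS] for $\mathrm{GL}_n$: deduce cofreeness from the Borel–Yang theorem, then compare primitive elements. Emery [Em] earlier applied Borel–Yang to hyperbolic volumes. The key point here is that the determinant-twisted homology of $O(V)$ vanishes in all degrees $\le2n$ except $2n-1$.

Theorem C uses Borel's regulator theorem, whereas Brown's argument gives an independent proof of its analogue in his cases. We make no claim about torsion or transcendental vertices.

## 2. Results quoted

**(F1) Framed motives** ([DG, §§1–2], [Go]). For $F$ of infinite degree, take the direct limit over number fields. Put $\omega_j(M)=\mathrm{Hom}(\mathbb Q(j),\mathrm{gr}^W_{-2j}M)$. The space $\mathcal A_n(F)$ is spanned by matrix coefficients $[M,v,f]$ with $v\in\omega_j(M)$ and $f\in\omega_{j+n}(M)^\vee$. These are bilinear, invariant under Tate twists, and satisfy $[M,v,f\circ\phi]=[M',\phi v,f]$ for $\phi:M\to M'$. The product is the tensor product, and
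$$\Delta[M,v,f]=\sum_e[M,e,f]\otimes[M,v,e^\vee],$$
where $e$ runs over a graded basis of $\omega(M)$.

The category $\mathrm{MT}(F)$ is that of finite-dimensional graded $\mathcal A(F)$-comodules. The primitive elements of degree $n$ form $E_n(F)=E_n(\overline{\mathbb Q})^{\mathrm{Gal}(\overline{\mathbb Q}/F)}$. Since $\mathrm{Ext}^2$ vanishes, $\mathcal A(F)$ is *cofree*: as a coalgebra it is isomorphic to the tensor coalgebra $T(P)$ on its primitives $P$.

**(F2) Regulators** ([Bo1], [Bo2], [Bu], [DG, §1.6]). Represent $\xi\in E_n(\overline{\mathbb Q})$ by a framed extension $(M,v,f)$ of $\mathbb Q(-n)$ by $\mathbb Q(0)$. View $v$ in the Hodge filtration step $F^nM_{dR}$, and extend $f$ to a rational Betti functional $\gamma$. Put
$$\mathrm{reg}(\xi)=\mathrm{Re}\big(\gamma(v)/(2\pi i)^{n-1}\big).$$
Then $\mathrm{reg}(c\xi)=(-1)^{n-1}\mathrm{reg}(\xi)$. In the notation of Theorem C, $\dim E_n(k)=\ell$. For any basis $\xi_j$ of $E_n(k)$,
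$$\zeta_k^*(1-n)\in\mathbb Q^\times\det(\mathrm{reg}(\sigma_i\xi_j)).$$

**(F3) The Borel–Yang theorem** ([BY, Theorem 2.1]; [BW, XIII.3.9] for anisotropic groups; see also [Em, Theorem 4.1]). If $G$ is a simply connected, absolutely almost simple $k$-group, then restriction
$$H^*_{ct}(G(k\otimes\mathbb R);\mathbb R)\to H^*(G(k);\mathbb R)$$
is an isomorphism, with $G(k)$ discrete. By restriction of scalars and the Künneth formula, the same holds for all simply connected semisimple groups.

**(F4) Continuous cohomology** ([BW], [GHV]). The real continuous cohomology of $SO_{2n}(\mathbb C)$ is the cohomology of its compact dual $SO(2n)$. This is an exterior algebra on primitive classes of degrees $3,7,\dots,4n-5$ and one further primitive class $y$ of degree $2n-1$. Conjugation by a reflection negates $y$ and fixes the other generators.

The continuous cohomology of $SO(p,2n-p)$ is the cohomology of the unoriented Grassmannian $\mathrm{Gr}_p(\mathbb R^{2n})$. For even $p$, it is generated by Pontryagin classes of the tautological bundle. For odd $p$, it is a free module over the Pontryagin subring on $1$ and one class of degree $2n-1$.

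Finally, for a point $x$ of hyperbolic space, the cocycle $\mathrm{vol}(g_0x,\dots,g_{2n-1}x)$ is nonzero in $H^{2n-1}_{ct}(O(2n-1,1);\mathbb R_{\det})$. Under the van Est isomorphism it corresponds to the volume form [Du].

## 3. Homology of orthogonal groups

For a real or complex quadratic space $W$ of dimension $2n$, put $\mathcal B(W)=H^{2n-1}_{ct}(O(W);\mathbb R_{\det})$.

**Lemma 3.1.** *Let $n\ge2$. Then $H^1_{ct}(SO(W);\mathbb R)=0$, and $H^j_{ct}(O(W);\mathbb R_{\det})=0$ for $j\le2n$ with $j\ne2n-1$. The space $\mathcal B(W)$ is a line if $W$ is complex or real of negative determinant, and is zero otherwise. For real $W$, restriction $\mathcal B(W_{\mathbb C})\to\mathcal B(W)$ is onto.*

*Proof.* The twisted cohomology is the $(-1)$-eigenspace of a reflection on $H^*_{ct}(SO(W))$. Reflections fix Pontryagin classes. So everything follows from (F4) once we show that $y$ restricts nontrivially to $SO(p,2n-p)$ for odd $p$.

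Let $\theta$ be conjugation by $\mathrm{diag}(1_p,-1_{2n-p})$, which has determinant $-1$. On compact duals, restriction is, up to a nonzero scalar in each degree, pullback along the Cartan embedding $\mathrm{Gr}_p(\mathbb R^{2n})\to SO(2n)$. Its composite with the projection $SO(2n)\to\mathrm{Gr}_p(\mathbb R^{2n})$ is $g\mapsto g\theta(g)^{-1}$. As $y$ is primitive, this composite pulls $y$ back to $y-\theta^*y=2y\ne0$. ∎

For $V$ of dimension $2n$ over $F$, put
$$P^i(V)=H_{2n-1+i}(O(V);\mathrm{or}(V)),\qquad P(V)=P^0(V).$$

**Proposition 3.2.**

(a) *$P^i(V)=0$ for $i<0$ and for $i=1$.*

(b) *If $F=k$ and $n\ge2$, then $\mathrm{Hom}(P(V),\mathbb R)=\bigoplus_{v\mid\infty}\mathcal B(V_v)$, once an orientation is fixed.*

(c) *If $n\geq2$ and $F\subset F'\subset\overline{\mathbb Q}$, then $P(V)\to P(V_{F'})$ is injective.*

*Proof.* If $n=1$, then $SO(V)$ is abelian and a reflection acts on it by inversion. So $H_j(O(V);\mathrm{or}(V))$ is $\Lambda^j(SO(V)\otimes\mathbb Q)$ for odd $j$ and zero for even $j$. This gives (a).

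Let $n\ge2$. Homology commutes with direct limits, so we may assume that all fields are number fields. The map $\mathrm{Spin}(V)(k)\to SO(V)$ has finite kernel. Its cokernel embeds in the locally finite group $k^\times/k^{\times2}$. By the Hochschild–Serre spectral sequence and (F3),
$$H^*(SO(V);\mathbb R)=\Big(\bigotimes_{v\mid\infty}H^*_{ct}(SO(V_v)^\circ)\Big)^{SO(V)}=\bigotimes_{v\mid\infty}H^*_{ct}(SO(V_v)).$$
The second equality holds because $SO(V)$ meets every component of $\prod_vSO(V_v)$. To see this, take products of two reflections and use the density of $V$ in $\prod_vV_v$.

A reflection acts diagonally on the tensor product. Its $(-1)$-eigenspace is spanned by tensors with at least one anti-invariant factor. By Lemma 3.1, in total degree $\le2n$ that factor has degree $2n-1$ and all the others have degree $0$. This proves (a) and (b).

The dual of the map in (c) is the sum of the restrictions $\mathcal B(V_w)\to\mathcal B(V_v)$ for $w\mid v$. It is onto by Lemma 3.1. ∎

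## 4. The structure of the scissors congruence groups

The filtration by dimension of span used here is standard; compare [Du], [Ca] and [CZ].

### 4.1. Complexes of points

Let $V$ have any dimension $d\geq1$. Give the exterior $\mathbb Q$-algebra on the set $\mathbb P(V)(F)$ the graded derivation $\partial$ with $\partial x=1$ for each point $x$. Let $C(V)$ be the subcomplex spanned by wedges of admissible sets. The degree is the number of points, so $C_0=\mathbb Q$.

The complex $C(V)$ is acyclic. Indeed, given finitely many admissible sets, there is a point $y$ that can be added to each of them preserving admissibility. One only needs the projection of $y$ to $U^\perp$ to be anisotropic for finitely many proper nondegenerate $U$. This is a nonempty Zariski-open condition. Then $z=\partial(y\wedge z)$ for any cycle $z$ supported on these sets.

Let $\Phi_p\subset C(V)$ be spanned by the sets whose span has dimension $\le p$. Put
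$$B(V)=C(V)/\Phi_{d-1},\qquad \mathrm{St}(V)=H_d(B(V)),$$
with $B(0)=\mathrm{St}(0)=\mathbb Q$. Then $\Phi_p/\Phi_{p-1}=\bigoplus B(U)$, summed over the nondegenerate $U\subset V$ of dimension $p$. For even $d$, the definitions give
$$S(V)=H_0(O(V);\mathrm{St}(V)\otimes\mathrm{or}(V)).$$

The *polar* $x^*$ of a simplex $x$ has as its $j$th vertex the line orthogonal to all $x_i$ with $i\ne j$. It is a simplex, and $x^{**}=x$.

**Lemma 4.1.** *The complex $B(V)$ has homology only in degree $d$. The rule $x\mapsto x^*$ defines an automorphism of $\mathrm{St}(V)$.*

*Proof.* By induction on $d$, for $p<d$ the complex $\Phi_p$ has no homology above degree $p$. So $H_j(B(V))=H_{j-1}(\Phi_{d-1})=0$ for $j>d$. There are no chains in $B(V)$ below degree $d$.

Since $H_{d-1}(\Phi_{d-2})=0$, the boundary embeds $\mathrm{St}(V)$ in $\bigoplus_{\dim U=d-1}\mathrm{St}(U)$. Iterating embeds $\mathrm{St}(V)$ in the vector space on full flags. Up to a sign depending only on $d$, a simplex $x$ goes to
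$$\sum_\tau\mathrm{sgn}(\tau)\big(\langle x_{\tau1}\rangle\subset\langle x_{\tau1},x_{\tau2}\rangle\subset\cdots\big).$$
Taking orthogonal complements of flags turns this sum into $(-1)^{d(d-1)/2}$ times the sum for $x^*$. ∎

### 4.2. The Dehn invariant on chains

Let $U\subset V$ be nondegenerate of dimension $p$, with $0<p<d$. Send a point $x\in\mathbb P(U)$ to $x\otimes1$. Send any other point $x$ to $1\otimes\bar x$, where $\bar x$ is its projection to $U^\perp$. This extends to a homomorphism of graded algebras. It commutes with $\partial$ because it does so on generators.

In the first factor, discard the wedges that do not span $U$. If $U$ is spanned by part of an admissible set, the projections of the remaining points outside $U$ are admissible. Summing over $U$, we therefore obtain an $O(V)$-equivariant chain map
$$D_p:C(V)\to\bigoplus_{\dim U=p}B(U)\otimes C(U^\perp).$$
It kills $\Phi_{p-1}$ and maps $\Phi_{p+j}$ into $\bigoplus B(U)\otimes\Phi_j$. On $\Phi_p/\Phi_{p-1}=\bigoplus B(U)\otimes\Phi_0$ it is the identity.

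In particular, $D_p$ induces $B(V)\to\bigoplus B(U)\otimes B(U^\perp)$. For $d=2n$ and $p=2a$, this gives the component $\Delta_{a,n-a}$ of the Dehn invariant, which is therefore well defined. It is coassociative, since both iterates are the same sum over pairs $I\subset J$.

The join visibly respects relations 1–3. A join of simplices in two odd-dimensional spaces is zero in $S(F)$, since the isometry $(1,-1)$ fixes it and has determinant $-1$. So only joins of faces with even numbers of vertices contribute to the Dehn invariant of a join. Hence the coproduct is multiplicative, and $S(F)$ is a connected graded Hopf algebra.

### 4.3. Cofreeness

Below, $[U]$ runs over isometry classes of nondegenerate subspaces of $V$. By Witt's theorem these are the $O(V)$-orbits, with stabilizers $O(U)\times O(U^\perp)$. Put $S^i(V)=H_i(O(V);\mathrm{St}(V)\otimes\mathrm{or}(V))$.

**Theorem 4.2.** *Let $\dim V=2n$. Then $S^1(V)=0$, and there is a natural filtration*
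$$P(V)=X_0\subset X_1\subset\dots\subset X_{2n-1}=S(V).$$
*For odd $p$ we have $X_p=X_{p-1}$. For $p=2a>0$ there is an exact sequence*
$$0\to X_{p-1}\to X_p\xrightarrow{\ \Delta_{a,n-a}\ }\bigoplus_{[U],\ \dim U=p}S(U)\otimes P(U^\perp)\to0.$$
*In particular, $P(V)$ is the kernel of the Dehn invariant.*

*Proof.* We use induction on $n$. Write $C=C(V)$. For $0<p<2n$ put
$$T_p=\bigoplus_{\dim U=p}B(U)\otimes\big(C(U^\perp)/\Phi_0\big).$$
Let $X_p^i$ and $T_p^i$ be the hyperhomology of $O(V)$ in degree $2n+i$, with coefficients in $(C/\Phi_p)\otimes\mathrm{or}(V)$ and $T_p\otimes\mathrm{or}(V)$ respectively.

The only homology of $C/\Phi_0$ is $\mathbb Q$ in degree $1$. Together with Lemma 4.1 this gives
$$X_0^i=P^i(V),\qquad X_{2n-1}^i=S^i(V).$$

The map $D_p$ sends the short exact sequence
$$0\to\Phi_p/\Phi_{p-1}\to C/\Phi_{p-1}\to C/\Phi_p\to0$$
to the short exact sequence
$$0\to\bigoplus B(U)\to\bigoplus B(U)\otimes C(U^\perp)\to T_p\to0.$$
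It is an isomorphism on the left terms, and the middle term of the second sequence is acyclic. So the long exact sequence of the first can be written
$$\cdots\to T_p^{i+1}\to X_{p-1}^i\to X_p^i\xrightarrow{D_p}T_p^i\to X_{p-1}^{i-1}\to\cdots.\tag{1}$$

We compute $T_p^i$ by Shapiro's lemma. If $p$ is odd, the central element $(-1,1)$ of $O(U)\times O(U^\perp)$ acts trivially on points and by $-1$ on $\mathrm{or}(V)$. Hence $T_p^i=0$ for all $i$. If $p$ is even, the Künneth formula gives
$$T_p^i=\bigoplus_{[U]}\ \bigoplus_{s+t=i}S^s(U)\otimes P^t(U^\perp).$$
By Proposition 3.2(a) and the inductive hypothesis $S^1(U)=0$, this vanishes for $i<0$ and for $i=1$. For $i=0$ it equals $\bigoplus S(U)\otimes P(U^\perp)$.

The groups $X_0^i$ also vanish for $i<0$ and $i=1$, by Proposition 3.2(a). By (1) and induction on $p$, so do all the $X_p^i$. In particular $S^1(V)=0$. At $i=0$, sequence (1) now reads
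$$0\to X_{p-1}^0\to X_p^0\to T_p^0\to0.$$
Put $X_p=X^0_p$. The map $D_p$ commutes with the projections $C/\Phi_p\to B(V)$ and $T_p\to\bigoplus B(U)\otimes B(U^\perp)$. So the surjection $X_p\to T_p^0$ is the restriction of $\Delta_{a,n-a}$. ∎

**The hyperbolic case.** For Lorentzian $V$, let $C^h(V)\subset C(V)$ be spanned by wedges of points with $q<0$. Every finite set of such points is admissible, so $C^h(V)$ is acyclic. The nonzero subspaces they span are Lorentzian. Define $B^h$ as before. Then $D_p$ maps $C^h(V)$ to $\bigoplus B^h(U)\otimes C(U^\perp)$.

The proofs of the first assertion of Lemma 4.1 and of Theorem 4.2 apply word for word. So Theorem 4.2 holds with $S^h(V)$ and $S^h(U)$, where $U$ runs over Lorentzian subspaces. The inclusion $C^h(V)/\Phi_0\to C(V)/\Phi_0$ is a quasi-isomorphism, so $S^h(V)\to S(V)$ is the identity on $P(V)$. For any point $x$ with $q(x)<0$, the inclusion $P(V)\subset S^h(V)$ is induced by the equivariant chain map
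$$(g_0,\dots,g_j)\mapsto g_0x\wedge\dots\wedge g_jx.\tag{2}$$

**Corollary 4.3.** *The coalgebra $S(F)$ is cofree on $\bigoplus_VP(V)$, by an isomorphism under which*
$$S(V)\cong\bigoplus_{V_1\perp\dots\perp V_r\cong V}P(V_1)\otimes\dots\otimes P(V_r).$$
*The same formula holds for $S^h(V)$ with $V_1$ Lorentzian. In both cases the Dehn invariant becomes deconcatenation.*

*Proof.* For each class $V$, choose a linear retraction $\rho:S(V)\to P(V)$. By Theorem 4.2, the map
$$\big(\rho,(1\otimes\rho)\bar\Delta\big):S(V)\to P(V)\oplus\bigoplus_{[U]}S(U)\otimes P(U^\perp)$$
is triangular with bijective diagonal entries. So it is bijective. Apply this repeatedly to the left factor. We find that $\sum_r\rho^{\otimes r}\bar\Delta^{(r)}$ is bijective, where $\bar\Delta^{(r)}$ is the iterate with $r$ factors. By coassociativity, this map carries $\bar\Delta$ to deconcatenation. The hyperbolic case is identical. ∎

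## 5. The motive of a simplex

The results of this section are essentially Goncharov's [Go]; see also [Br, §5]. We give proofs in our conventions.

**Proposition 5.1.** *Suitably normalized, the framed motives $h(x)$ define a homomorphism of graded Hopf algebras $\mathrm{mot}:S(F)\to\mathcal A(\overline{\mathbb Q})$. For $V$ defined over $F$, a simplex $x$ in $V_{\overline{\mathbb Q}}$, and $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/F)$,*
$$\sigma\,\mathrm{mot}[x;o]=\chi_V(\sigma)\,\mathrm{mot}[\sigma x;o].\tag{3}$$

*Proof.* It suffices to construct the homomorphism over $\overline{\mathbb Q}$.

*Framings.* For nondegenerate $U$, let $Y_U=\mathbb P(U)\smallsetminus\{q=0\}$. Its motive is mixed Tate. For $U\neq 0$, the space $Y_U(\mathbb C)$ deformation retracts onto the real projective space of a positive definite real form of $U$. Its rational cohomology consists of $H^0=\mathbb Q(0)$ and, if $\dim U=2a$, also $H^{2a-1}=\mathbb Q(-a)$.

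Let $o^\vee$ be the constant top-degree form on $V$ dual to $o$. Let $\eta_o$ be the contraction of $o^\vee/q^n$ with the Euler vector field. Its integral over the real projective space above is $\pm(\pi i)^n/(n-1)!$. So $\eta_o$ is a basis of $\omega_{-n}H^{2n-1}(Y_V)$.

For an admissible set $A$, put $h_A=H^{2n-1}(Y_V,\bigcup_{y\in A}Y_{y^\perp})$. It is computed by the spectral sequence
$$E_1^{s,t}=\bigoplus_{J\subset A,\ |J|=s}H^t(Y_{\langle J\rangle^\perp}),$$
whose nonzero rows are pure of distinct weights. Thus $\mathrm{gr}^W_{2n}h_A=H^{2n-1}(Y_V)$. Also $\omega_0(h_A)^\vee=H_{2n-1}(N_A)$, where $N_A\subset C(V)$ is spanned by the subsets of $A$ that do not span $V$.

For a simplex $x$ with polar $(y_1,\dots,y_{2n})$, we have $h(x)=h_{\{y_1,\dots,y_{2n}\}}$. Its weight $0$ part has rank one, and
$$\mathrm{gr}^W_{2a}h(x)=\bigoplus_{|I|=2a}H^{2a-1}(Y_{\langle x_I\rangle})\qquad(1\le a\le n).\tag{4}$$
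Let $f_x$ be the class of $\partial(y_1\wedge\dots\wedge y_{2n})$. Up to a sign depending only on $n$, it is the functional given by any singular simplex in $Y_V(\mathbb C)$ whose faces lie in the corresponding faces of $x$. Define
$$m[x;o]=[h(x),\eta_o,f_x].$$
Relations 1 and 2 hold for $m$, and so does (3), since the formula for $\eta_o$ is Galois equivariant. For $n=1$ we have $Y_V\cong\mathbb G_m$, and $m[x;o]$ is a fixed nonzero multiple of the Kummer class of $x_2/x_1$.

*Additivity.* By Lemma 4.1, it suffices to check relation 3 for the function $y\mapsto m[y^*;o]$. Let $A=\{y_0,\dots,y_{2n}\}$ be admissible. The morphism $h_A\to h_{A\smallsetminus y_i}$ shows that the $i$th term equals
$$[h_A,\ \eta_o,\ \partial(y_0\wedge\dots\widehat{y_i}\dots\wedge y_{2n})].$$
If $A\smallsetminus y_i$ does not span $V$, this expression is zero, because the cycle is a boundary in $N_A$. The alternating sum vanishes since $\partial^2=0$.

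*Coproduct.* Let $a+b=n$ with $a,b\geq1$. Let $|I|=2a$, $U=\langle x_I\rangle$ and $W=U^\perp$. Let $e_I$ be the class of $\eta_{o_I}$ in (4). By (F1),
$$\Delta_{a,b}\,m[x;o]=\sum_I[h(x),e_I,f_x]\otimes[h(x),\eta_o,e_I^\vee].$$
The faces contained in $U$ give a morphism $h(x_I)\to h(x)$. It identifies the first factor with $\pm m[x_I;o_I]$.

Let $h'$ be $H^{2n-1}$ of $Y_V$ relative to only those facets that contain $U$. Its graded pieces are the summands of (4) indexed by supersets of $I$. The morphism $h(x)\to h'$ identifies the second factor with $[h',\eta_o,e_I^\vee]$. The facets in question are $L_j\perp U$, where the $L_j\subset W$ are the facets of $x^I$. We claim that
$$h'\cong h(x^I)(-a).\tag{5}$$

Since $U$ is a sum of split planes, it suffices to add one plane at a time. So consider a space $W'$ with a nonempty hyperplane arrangement whose intersections are nondegenerate, and replace its form $q'$ by $q'+st$. In the new quadric complement, the divisor $s=0$ is a line bundle over $Y_{W'}$. Its complement is isomorphic to $W'\times\mathbb G_m$, by
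$$[w:1:t]\mapsto(w,\ q'(w)+t).$$
Both descriptions hold compatibly on all strata. The relative cohomology of the complement vanishes, since $W'$ and all its linear subspaces are contractible. The Gysin map is therefore an isomorphism, raising degree by $2$ and twisting by $-1$. This proves (5).

The extreme weight pieces in (5) have rank one. So the $I$th term is
$$\lambda\,\mathrm{sgn}(I)\,m[x_I;o_I]\otimes m[x^I;o^I]$$
for some $\lambda\in\mathbb Q^\times$, obtained by comparing framings in Betti cohomology. After renumbering and applying an isometry, we may fix $I$, $V$, $U$ and the orientations. The comparison makes sense for complex simplices and is locally constant in families. The simplices with $\langle x_I\rangle=U$ form a Zariski-open, hence connected, subset of $\mathbb P(U)^{2a}\times\mathbb P(V)^{2b}$. So $\lambda=\lambda_{a,b}$ depends only on $a$ and $b$, and
$$\Delta_{a,b}\,m=\lambda_{a,b}\,(m\otimes m)\Delta_{a,b}.$$

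*Product.* Let $x$ and $x'$ be simplices in $U$ and $W$, with join $x*x'$ in $V=U\perp W$. Let $\iota=(1,-1)\in O(V)$. It fixes both framings of $h(x*x')$. There is a morphism
$$Y_U\times Y_W\times\mathbb A^1\to Y_V/\iota,\qquad([u],[w],t)\mapsto[\sqrt t\,u+\sqrt{1-t}\,w],$$
where $q(u)=q(w)=1$. It sends the faces of $x$, the faces of $x'$, and the loci $t=0,1$ into faces of $x*x'$. So it induces a morphism $h(x*x')^\iota\to h(x)\otimes h(x')$.

The product of two singular simplices with $[0,1]$ maps onto their join. Hence $f_x\otimes f_{x'}$ pulls back to $\pm f_{x*x'}$. The top weight pieces have rank one. By the same connectedness argument, $m(zz')=\mu_{a,b}\,m(z)m(z')$ in degrees $(a,b)$, for a constant $\mu_{a,b}\in\mathbb Q$.

*Normalization.* Put $\kappa_1=1$ and $\kappa_n=\kappa_{n-1}/\lambda_{n-1,1}$. Define $\mathrm{mot}=\kappa_nm$ in degree $n$. It satisfies the same identities with new constants $\lambda',\mu'$, and $\lambda'_{n-1,1}=1$.

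Let $\delta$ be the component of the iterated coproduct in degrees $(1,\dots,1)$. Then $\delta\,\mathrm{mot}=\mathrm{mot}^{\otimes n}\delta$. This map is nonzero, because $\delta$ is onto $S_1(\overline{\mathbb Q})^{\otimes n}$ by Corollary 4.3 and $\mathrm{mot}\neq0$ in degree $1$. Computing it through $\Delta_{a,b}$ gives $\lambda'_{a,b}=1$. Finally, $\delta$ takes products to shuffle products, and the shuffle algebra is a domain. So $\mu'_{a,b}=1$. ∎

**Proposition 5.2.** *There is $c_n\in\mathbb Q^\times$ such that, for Lorentzian $V$ of dimension $2n$ and $z\in P(V)\subset S^h(V)$,*
$$\mathrm{reg}(\mathrm{mot}\,z)=c_n\,\pi^{1-n}\,\mathrm{vol}(z).$$

*Proof.* Orient hyperbolic space by the real vector $i^{1-n}o$. Then $\eta_o=\pm i^{n-1}d\mathrm{vol}$, and $d\mathrm{vol}$ is an algebraic form defined over $\mathbb R$. This top-degree form has a pole of order $n$ along the quadric, which is transversal to all faces. So its relative class lies in $F^n$, by the comparison of the Hodge and pole order filtrations [De, 3.1.11].

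Write $z=\sum_j a_j[x^{(j)};o]$. Then $m(z)=[N,v,f]$, where $N=\bigoplus h(x^{(j)})$, $v=(\eta_o)_j$ and $f=\sum a_jf_{x^{(j)}}$. Up to a universal sign, the geodesic simplices give a Betti functional $\gamma$ that extends $f$ and satisfies $\int_\gamma d\mathrm{vol}=\mathrm{vol}(z)$.

Each face spans a Lorentzian space $U$. If $\dim U=2a$, then $Y_U(\mathbb C)$ retracts onto $\mathbb P(i\mathbb R\oplus\mathbb R^{2a-1})$, on which complex conjugation is a reflection. By (4), conjugation acts by $-1$ on the Betti realization of $N/W_0N$. Hence, for any other rational extension $\gamma'$ of $f$, the integral of $d\mathrm{vol}$ over $\gamma'-\gamma$ is purely imaginary.

Let $N'\subset N$ be the subobject generated by $v$. Let $M$ be its quotient by the largest subobject killed by $f$. Since $m(z)$ is primitive, $M$ is either zero or the extension representing $m(z)$. Choose a Betti functional on $M$ extending $f$, and pull it back to $N'$. It agrees with $f$ on $N'\cap W_0N$, so it extends to a functional $\gamma'$ as above. Therefore
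$$\mathrm{reg}(m(z))=\pm(2\pi)^{1-n}\,\mathrm{Re}\int_{\gamma'}d\mathrm{vol}=\pm(2\pi)^{1-n}\,\mathrm{vol}(z).\qquad∎$$

## 6. Proof of Theorem B

By Theorem 4.2, Corollary 4.3 and their hyperbolic versions, it remains to show that $\mathrm{mot}:P(V)\to E(V)$ is bijective. It takes values in $E(V)$ by Proposition 5.1. Passing to direct limits, we may assume $F=k$.

**The case $n=1$.** Here $P(V)=SO(V)\otimes\mathbb Q$, and a rotation $g$ gives the segment $[x,gx;o]$. Its eigenvalue $t$ on a fixed isotropic line of $V_{\overline{\mathbb Q}}$ identifies $SO(V)$ with $k^\times$ if $V$ is split. Otherwise it identifies $SO(V)$ with the norm-one subgroup of $k(\sqrt{-\det V})^\times$. In both cases, tensoring with $\mathbb Q$ gives $E(V)$. The rotation acts on $Y_V\cong\mathbb G_m$ by $t^2$, so $\mathrm{mot}$ is a nonzero multiple of this identification.

From now on $n\ge2$.

**The dimensions agree.** Apply (F2) to $k$ and to $k(\sqrt{(-1)^n\det V})$. Each complex place of $k$ contributes $1$ to $\dim E(V)$. A real place $v$ contributes $1$ if $\chi_V$ takes the value $(-1)^{n-1}$ on complex conjugation at $v$, and $0$ otherwise. This condition says exactly that $\det V_v<0$. By Lemma 3.1 and Proposition 3.2(b), $\dim P(V)=\dim E(V)$.

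**Injectivity.** By Proposition 3.2(c), it suffices to prove injectivity over $\overline{\mathbb Q}$. There all spaces of dimension $2n$ are isometric. So we may take $V$ to be the space over $\mathbb Q$ with form $-t_0^2+t_1^2+\dots+t_{2n-1}^2$.

Fix $o$, and let $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ act on $P(V_{\overline{\mathbb Q}})$ through its action on the orthogonal group. By (3), the kernel of $\mathrm{mot}$ is Galois stable. Suppose it contains $z\ne0$. Then $z\in P(V_L)$ for some totally imaginary number field $L\subset\mathbb C$ that is Galois over $\mathbb Q$.

By Proposition 3.2(b), one of the lines $\mathcal B(V_w)$, with $w$ an infinite place of $L$, does not vanish on $z$. The Galois group permutes these lines transitively. Replacing $z$ by a conjugate, we may assume $\beta(z)\ne0$, where $\beta$ generates the line belonging to the inclusion $L\subset\mathbb C$.

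The classes $\beta$ and $c^*\beta$ lie in this same line. They have the same restriction to $O(V_{\mathbb R})$, and it is nonzero by Lemma 3.1. So $c^*\beta=\beta$. Hence $z'=z+cz$ satisfies
$$\beta(z')\ne0,\qquad\mathrm{mot}(z')=0.$$

Put $k'=L\cap\mathbb R$. By Proposition 3.2(c), $P(V_{k'})\subset P(V_L)^c$. Since $\det V=-1$, the dimension of $P(V_{k'})$ is the number of infinite places of $k'$. This is the number of $c$-orbits of infinite places of $L$. Since $c$ permutes the lines $\mathcal B(V_w)$, that number is an upper bound for $\dim P(V_L)^c$. So $P(V_{k'})=P(V_L)^c$, and
$$z'\in P(V_{k'})\subset S^h(V_{k'}).$$

By Lemma 3.1 and (F4), the restriction of $\beta$ to $O(2n-1,1)$ is a nonzero multiple of the volume class. By (2), it follows that $\mathrm{vol}(z')\ne0$. Proposition 5.2 now gives $\mathrm{mot}(z')\ne0$, a contradiction. ∎

## 7. Proofs of Theorems A, C and D

**Lemma 7.1.** *Let $\phi:R\to R'$ be a map of connected graded coalgebras. If $\phi$ is injective on primitives, it is injective. If $R$ is cofree and $\phi$ is bijective on primitives, it is bijective.*

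*Proof.* A nonzero homogeneous element of least degree in the kernel is primitive. This gives the first claim.

For the second, write $R=T(P)$ and regard it as a subspace of $R'$. Extend the projection $T(P)\to P$ to a graded linear map $R'\to P$. This induces a coalgebra map $\psi:R'\to T(P)$ with $\psi\phi=\mathrm{id}$. By the first claim $\psi$ is injective, so $\phi$ is onto. ∎

**Proof of Theorem A.** In the description of Corollary 4.3, $\mathcal Q(F)$ is spanned by the words for which every initial sum $V_1\perp\dots\perp V_j$ is split. By Witt cancellation, these are the words in which every $V_j$ is split. So $\mathcal Q(F)$ is a subcoalgebra, cofree on $\bigoplus_nP(\Sigma_n)$. It is a subalgebra because the coproduct is multiplicative and sums of split spaces are split.

By Lemma 7.1 and (F1), $\mathcal A(F)$ embeds in $\mathcal A(\overline{\mathbb Q})$. Consider the graded subcoalgebra
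$$R'=\mathrm{mot}(\mathcal Q(F))+\mathcal A(F)\subset\mathcal A(\overline{\mathbb Q}).$$
The characters $\chi_{\Sigma_n}$ are trivial, so by (3) the group $\mathrm{Gal}(\overline{\mathbb Q}/F)$ fixes $R'$ pointwise. Hence the primitives of $R'$ are exactly $\bigoplus_nE_n(F)$.

Both maps $\mathcal Q(F)\to R'$ and $\mathcal A(F)\to R'$ have cofree source. Both are bijective on primitives, the first by Theorem B. By Lemma 7.1 both are isomorphisms, so $\mathcal Q(F)\cong\mathcal A(F)$. Over $\overline{\mathbb Q}$ every even-dimensional space is split, so $\mathcal Q(\overline{\mathbb Q})=S(\overline{\mathbb Q})$.

Now let $M\in\mathrm{MT}(k)$. By what we have proved, its matrix coefficients lie in the coefficient coalgebra $R_N\subset\mathcal A(\overline{\mathbb Q})$ of a finite sum $N$ of motives $h(x)$, with each $x$ a $k$-rational simplex in a split space. The coaction embeds $M_{\overline{\mathbb Q}}$ in a finite sum of twists of the comodule $R_N$. In turn, $R_N$ is a quotient of a finite sum of twists of $N$. ∎

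In particular, $\bigwedge^\ell P(\Sigma_n)\cong\det E_n(k)$ for $n\geq2$. A generator is a combination of tensor products of motives of $k$-rational simplices. By (F2), its regulator lies in $\mathbb Q^\times\zeta_k^*(1-n)$. So Brown's Dedekind zeta motive exists for every $k$ and every $n\ge2$.

**Proof of Theorem C.** Let $\xi_1,\dots,\xi_\ell$ be a basis of $E_n(k)$. Put $L_i=\sigma_i(k)\cdot c\sigma_i(k)$ and $F_i=L_i\cap\mathbb R$. If $n$ is odd, put $u_i=1$. If $n$ is even, then $L_i\ne F_i$, and we write $L_i=F_i(\sqrt{-u_i})$ with $0<u_i\in F_i$. Let $V_i$ be the Lorentzian space over $F_i$ with form
$$-u_it_0^2+t_1^2+\dots+t_{2n-1}^2.$$
Its character $\chi_{V_i}$ is trivial for odd $n$, and is the character of $L_i/F_i$ for even $n$. Hence
$$\xi_{ij}=\sigma_i\xi_j+(-1)^{n-1}c\,\sigma_i\xi_j\in E(V_i).$$
By Theorem B, $\xi_{ij}=\mathrm{mot}(z_{ij})$ for some $z_{ij}\in S^h(V_i)$ with zero Dehn invariant. By Proposition 5.2 and (F2),
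$$c_n\,\pi^{1-n}\,\mathrm{vol}(z_{ij})=\mathrm{reg}(\xi_{ij})=2\,\mathrm{reg}(\sigma_i\xi_j).$$
Take determinants and apply (F2). ∎

**Proof of Theorem D.** Over $\overline{\mathbb Q}\cap\mathbb R$ there is one positive definite space and one Lorentzian space in each dimension. Let $P^s$ and $P^h$ be the sums of the groups $P(V)$ over the even-dimensional spaces of these two types.

By Corollary 4.3, $\mathbb Q\oplus\bigoplus_n\mathcal S_n$ is the cofree coalgebra $T(P^s)$, and $\bigoplus_n\mathcal H_n$ is the cofree right comodule $P^h\otimes T(P^s)$. The Dehn complexes are the graded pieces of their reduced cobar complexes. For a cofree coalgebra or comodule, this complex has cohomology only at the first term, where it is the space of cogenerators.

Theorem B identifies the cogenerators with $E(V)$. Finally, $\chi_V(c)$ is the sign of $(-1)^n\det V$. This is $(-1)^{n-1}$ in the Lorentzian case and $(-1)^n$ in the definite case. ∎
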